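\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Qb{\overline{\mathbb Q}}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\N{\mathcal N}

\begin{document}
\title{Finiteness theorems for semigroups of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a semigroup generated under composition by $r$ complex rational functions of degrees between $2$ and $d$. Assume that $S$ contains no Latt\`es map and no conjugate of $z^{\pm n}$ or $\pm T_n$. We show that the set of all relations in $S$ is described by a finite automaton whose size is effectively bounded in terms of $r$ and $d$ alone. Consequently, for given $r$ and $d$ only finitely many abstract semigroups occur, and for generators with algebraic coefficients freeness is decidable. If $S$ is defined over a number field $K$, we prove that the map $F\mapsto F(a)$ is injective on $S$ for all but finitely many $a\in\P^1(K)$. We also find the order of growth of the number of points of bounded height in every infinite orbit.
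\end{abstract}

\maketitle

\section{Introduction}
The theory of identities between compositions of rational functions goes back to the work of Fatou, Julia, and Ritt on commuting functions (\cite{Fa}, \cite{Ju}, \cite{Ri}). Call a rational function of degree at least two \emph{special} if it is a Latt\`es map or is conjugate to $z^{\pm n}$ or $\pm T_n$. Ritt proved that commuting non-special functions have a common iterate. Pakovich \cite{fin} strengthened this to a uniform finiteness theorem. He showed that for non-special $B$ the equation
\begin{equation}\label{semi}
A\circ X=X\circ B
\end{equation}
has only finitely many solutions $A,X$ up to M\"obius transformations and iterates of $B$, and he bounded their number in terms of $\deg B$.

Commutation and semiconjugacy are particular cases of the relation
\begin{equation}\label{rel}
A_{i_1}\circ A_{i_2}\circ\dots\circ A_{i_n}=A_{j_1}\circ A_{j_2}\circ\dots\circ A_{j_m}
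\end{equation}
between given rational functions $A_1,\dots,A_r$; see \cite{prob} for a survey from this point of view. For polynomials, such relations can be approached through Ritt's decomposition theory (\cite{ZM}, \cite{MS}). For two rational functions, Beaumont \cite{Be1}, sharpening a theorem of Bell, Huang, Peng, and Tucker \cite{BHPT}, proved that any non-trivial relation forces the functions to have the same preperiodic points. No such statement holds for more generators. For example, if $P,Q,R$ are arbitrary, $F=zR(z^2)$, and $G=zR(z)^2$, then the six functions $P$, $P\circ z^2$, $Q$, $z^2\circ Q$, $F$, $G$ satisfy the infinite series of relations
\[
(P\circ z^2)\circ F^{\circ n}\circ Q=P\circ G^{\circ n}\circ(z^2\circ Q),\qquad n\geq0.
\]
For an arbitrary number of generators, several sufficient conditions for freeness are known (\cite{Hi}, \cite{Hi2}).

In this paper, we prove a uniform finiteness theorem for all relations \eqref{rel} at once. A \emph{system of type $(r,d)$} is a tuple $\A=(A_1,\dots,A_r)$ of complex rational functions with $2\leq\deg A_i\leq d$. For a word $u=i_1\dots i_n$ of length $|u|=n$ in the alphabet $\Sigma=\{1,\dots,r\}$, we set
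\[
A_u=A_{i_1}\circ\dots\circ A_{i_n},\qquad A_\emptyset=z.
\]
We denote by $S(\A)$ the semigroup of all functions $A_u$, and we call $\A$ \emph{non-special} if $S(\A)$ contains no special function. This condition can be checked in finitely many steps (Remark \ref{check}). It holds, for instance, if every $A_i$ has at least five critical values, since a special function has at most four.

By an \emph{automaton} we mean a finite directed graph with a marked vertex, each of whose edges has a label $(i,\emptyset)$ or $(\emptyset,i)$, $i\in\Sigma$. The label of a path is the pair of words obtained by concatenating the labels of its edges coordinatewise. The automaton \emph{accepts} $(u,v)$ if this pair is the label of a path from the marked vertex to itself. Our main result is the following.

\begin{theorem}\label{t1}
There is a computable function $N(r,d)$ with the following property. For any non-special systems $\A$ and $\B$ of type $(r,d)$, there is an automaton with at most $N(r,d)$ vertices which accepts $(u,v)$ if and only if $A_u=B_v$.
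\end{theorem}

A \emph{relation} of $\A$ is a pair $(u,v)$ with $A_u=A_v$. Its length is $|u|+|v|$, and it is trivial if $u=v$. We call $\A$ \emph{free} if all its relations are trivial. Because the bound in Theorem \ref{t1} does not depend on the coefficients, we obtain the following statement.

\begin{theorem}\label{t2}
There is a computable function $M(r,d)$ such that the following holds for non-special systems of type $(r,d)$.
\begin{enumerate}
\item If $\deg A_i=\deg A_i'$ for all $i$, and $\A$, $\A'$ have the same relations of length at most $M(r,d)$, then they have the same relations. In particular, there are only finitely many semigroups $S(\A)$ up to isomorphism.
\item If $\A$ has no non-trivial relation of length at most $M(r,d)$, then $\A$ is free.
\end{enumerate}
\end{theorem}

Thus, although \eqref{rel} is an infinite list of equations, the free systems form a Zariski open subset of the set of non-special systems with given degrees. Moreover, there is an algorithm deciding whether a non-special system defined over $\Qb$ is free. For comparison, freeness is undecidable for semigroups of integer $3\times3$ matrices (see \cite{CN}).

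The method also applies to orbits. The next result is an analogue for semigroups of Silverman's specialization theorem \cite{Si}, over a fixed number field.

\begin{theorem}\label{t3}
Let $\A$ be a non-special system defined over a number field $K$. Then for all but finitely many $a\in\P^1(K)$ the map $F\mapsto F(a)$ is injective on $S(\A)$.
\end{theorem}

Let $h$ be the absolute logarithmic height. Denote by $n_a(t)$ the number of points of height at most $t$ in the orbit $\{F(a):F\in S(\A)\}$.

\begin{theorem}\label{t4}
Let $\A$ be a non-special system defined over $\Qb$. Then there are a real number $\rho\geq0$ and an integer $k\geq0$ such that, for every $a\in\P^1(\Qb)$ with infinite orbit,
\[
n_a(t)\asymp t^\rho(\log t)^k,\qquad t\to\infty.
\]
Only finitely many pairs $(\rho,k)$ occur for systems of a given type. If $\A$ is free and the degrees $\deg A_i$ are not all powers of one integer, then $\sum_i(\deg A_i)^{-\rho}=1$ and $n_a(t)/t^\rho$ has a finite positive limit.
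\end{theorem}

The last assertion proves a conjecture of Hindes (\cite{Hi}, Conjecture 1.3) for these systems. Bell, Hindes, and Zhong \cite{BHZ} obtained it for generic systems, along with the corresponding asymptotics in which functions are counted instead of points. Partially commutative semigroups are studied in \cite{Hi3}. Theorems \ref{t1}, \ref{t2}, and \ref{t3} all fail if special functions are allowed (Remark \ref{sharp}).

The proofs rest on a finiteness theorem for curves, of which the following is a simplified form. Throughout, a \emph{curve} is an irreducible curve in $\P^1\times\P^1$ which is neither vertical nor horizontal, and its genus is the geometric genus.

\begin{theorem}\label{t5}
Let $\A,\B$ be non-special systems of type $(r,d)$. There is a finite set $\N$ of rational curves, whose number and degrees are bounded by a computable function of $r$ and $d$, with the following property. Suppose that $C$ is a curve such that $(A_u,B_v)^{-1}(C)$ has a component of genus at most one for pairs $(u,v)$ with $\min\{|u|,|v|\}$ arbitrarily large. Then $C$ is the image of a curve from $\N$ under some map $(A_u,B_v)$.
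\end{theorem}

The closest earlier results concern the case $r=1$. They are the finiteness theorems of \cite{fin} and \cite{Be2}, and Pakovich's results on the curves $A^{\circ l}(x)=U(y)$, on periodic curves, and on intersections of orbits (\cite{mosc}, \cite{tame}, \cite{per}, \cite{int}). From \cite{fin} we take the plan of following a long chain of curves of small genus, and Lemma \ref{closure} is a variant of the genus estimates of \cite{gen}, \cite{low}. The automaton is modelled on the Sardinas--Patterson test for codes (see \cite{CN}), with curves in place of remainders of words. The set $\N$ plays the role of the nucleus of a contracting self-similar group \cite{Ne}. The new steps are a degree estimate valid for arbitrary compositions and for arbitrary components of reducible fiber products (Proposition \ref{orbit}), and a uniform rigidity statement (Proposition \ref{rigid}).

In the second section, we collect facts about ramification and show that long compositions have Galois closure of genus at least two. In the third section, we prove the degree estimate. The fourth section studies chains of curves and proves Theorem \ref{t5}. Theorems \ref{t1} and \ref{t2} are proved in the fifth section, and Theorems \ref{t3} and \ref{t4} in the sixth.

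\section{Ramification and Galois closures}
All function fields below have transcendence degree one over $\C$, and we identify their extensions with maps of compact Riemann surfaces. We often use that a subfield of a field of genus at most one has genus at most one. We also use that a non-constant map between surfaces of genus one is the quotient by a finite group of translations.

\subsection{Critical values}
For a non-constant map $\pi:Y\to R$ and a point $b\in R$, set
\[
\beta_b(\pi)=1-\frac{|\pi^{-1}(b)|}{\deg\pi}.
\]
Clearly, $\beta_b(\pi\circ\pi')\geq\beta_b(\pi)$, and $\beta_b(\pi)\geq1/\deg\pi$ if $b$ is a critical value. The Riemann--Hurwitz formula reads
\begin{equation}\label{rh}
\sum_b\beta_b(\pi)=2-2g(R)+\frac{2g(Y)-2}{\deg\pi}.
\end{equation}
In particular, this sum is at most two if $g(Y)\leq1$.

\begin{lemma}\label{absorb}
Suppose that a map $\pi:Y\to\P^1$ with $g(Y)\leq1$ factors through both $\pi_1:Y_1\to\P^1$ and $\pi_2:Y_2\to\P^1$. If $\deg\pi_1>2\deg\pi_2$, then every critical value of $\pi_2$ is a critical value of $\pi_1$.
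\end{lemma}
\begin{proof}
Otherwise \eqref{rh} gives
\[
2\geq\sum_b\beta_b(\pi)\geq\sum_b\beta_b(\pi_1)+\frac1{\deg\pi_2}\geq2-\frac2{\deg\pi_1}+\frac1{\deg\pi_2}>2.\qedhere
\]
\end{proof}

\begin{lemma}\label{count}
Let $E\subset\P^1$ be a set of $m$ points. There are at most $(n!)^m(nm)^3$ rational functions $F$ of degree $n\geq1$ whose critical values and whose values at $0,1,\infty$ all lie in $E$.
\end{lemma}
\begin{proof}
There are at most $(n!)^m$ choices for the monodromy, and it determines $F$ up to a M\"obius change of the variable. The variable is fixed by choosing which three points of $F^{-1}(E)$ are $0,1,\infty$.
\end{proof}

\subsection{Long compositions}
We recall the description of special functions by orbifolds (\cite{Mi}; \cite{fin}, Sections 2.2 and 2.4). Let $\nu:\P^1\to\{1,2,\dots,\infty\}$ be a function whose signature, that is, the list of its values different from one, is one of
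\begin{equation}\label{list}
\{2,2,2,2\},\ \{3,3,3\},\ \{2,4,4\},\ \{2,3,6\},\ \{\infty,\infty\},\ \{2,2,\infty\}.
\end{equation}
If $\deg W\geq2$ and $\nu(W(b))=\nu(b)\deg_bW$ for all $b$, then $W$ is special. Here $\deg_bW$ is the local degree. By the Galois closure of a rational function $W$ we mean that of the extension $\C(z)/\C(W)$.

\begin{proposition}\label{long}
There is a computable $L=L(r,d)$ such that, for any non-special system $\A$ of type $(r,d)$ and any word $u$ of length $L$, the Galois closure of $A_u$ has genus at least two.
\end{proposition}
\begin{proof}
Choose $l$ with $2^l>\max\{60,4d\}$, and set $L=l+r^4+4$. Let $u=i_1\dots i_L$, and suppose that the Galois closure $Z$ of $A_u$ has genus at most one. We have Galois coverings $x_j:Z\to\P^1$, $0\leq j\leq L$, with $x_{j-1}=A_{i_j}\circ x_j$. Let $\nu_j(b)$ be the common local degree of $x_j$ at the points over $b$. Then
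\begin{equation}\label{cov}
\nu_{j-1}(A_{i_j}(b))=\nu_j(b)\deg_bA_{i_j}.
\end{equation}
From now on we consider only $j\leq L-l$, so that $\deg x_j\geq2^l$.

If $g(Z)=1$, then by \eqref{rh} each $\nu_j$ has one of the first four signatures in \eqref{list}. If $g(Z)=0$, then the Galois group of $x_j$ is cyclic or dihedral, so the signature is $\{m_j,m_j\}$ or $\{2,2,m_j\}$ with $m_j>2d$. By \eqref{cov}, we have $\nu_j(b)=m_j$ if and only if $\nu_{j-1}(A_{i_j}(b))=m_{j-1}$. Hence \eqref{cov} remains true after every value $m_j$ is replaced by $\infty$. So in both cases we may assume that all the signatures belong to \eqref{list}.

We claim that for $0\leq j\leq r^4$ the function $\nu_j$ is determined by $F=A_{i_{j+1}\dots i_{j+4}}$. Note that $\deg F\geq16$. Let $e(b)$ be the largest local degree of $F$ over $b$. If $\nu_j(b)=\infty$, then $b$ has at most two preimages, so $e(b)\geq8$. If $\nu_j(b)$ is finite, then $\nu_j(b)\leq6$, and all local degrees over $b$ divide $\nu_j(b)$. Those which are proper divisors are at most three, and they occur only at points where $\nu_{j+4}>1$. There are at most four such points and $3\cdot4<16$, so $e(b)=\nu_j(b)$. This proves the claim.

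Among the $r^4+1$ words $i_{j+1}\dots i_{j+4}$ two coincide. Hence $\nu_j=\nu_{j'}$ for some $j<j'$. By \eqref{cov}, the function $A_{i_{j+1}\dots i_{j'}}$ is special, a contradiction.
\end{proof}

\begin{remark}\label{check}
Conversely, iterates of a special function, and hence their left factors, have Galois closure of genus at most one (see \cite{fin}, Section 2.3). So $\A$ is non-special if and only if the conclusion of Proposition \ref{long} holds for the $r^L$ words of length $L$.
\end{remark}

\section{Extensions of small genus}
In this section, $\A$ is a non-special system of type $(r,d)$. Let $x$ be an element of large degree in a function field $k$. We show that a root of the equation $A_u(X)=x$ can generate over $k$ a field of genus at most one only if its degree over $k$ is much smaller than $\deg A_u$.

\begin{lemma}\label{closure}
Let $W$ be a rational function of degree $n$, let $x\in k$ be non-constant, and let $W(x')=x$. Suppose that $k(x')$ has genus at most one and that $[k:\C(x)]>n\cdot n!$. Then the field $Z$ generated over $\C$ by the conjugates of $x'$ over $k$ has genus at most one.
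\end{lemma}
\begin{proof}
Since $[k(x'):k]\leq n$, the extension $k(x')/k$ has at most $2n$ branch points by \eqref{rh}. Its Galois closure $\tilde k$ has the same branch points, and $g(k)\leq1$. Therefore $2g(\tilde k)-2\leq2n[\tilde k:k]$. On the other hand, $[Z:\C(x)]\leq n!$, so $[\tilde k:Z]>n[\tilde k:k]$. If $g(Z)\geq2$, then $2g(\tilde k)-2\geq2[\tilde k:Z]>2n[\tilde k:k]$, a contradiction.
\end{proof}

\begin{proposition}\label{orbit}
There is a computable $c=c(r,d)\geq2$ with the following property. Let $Z$ be a function field of genus at most one, $G$ a finite group of its automorphisms over $\C$, and $x\in Z$ a non-constant element such that $A_u(x)$ is $G$-invariant. Then
\[
|Gx|\leq c\,2^{|u|/4}.
\]
\end{proposition}
\begin{proof}
If $g(Z)=0$, then $G$ has a cyclic subgroup of index at most $12$. If $g(Z)=1$, then the translations in $G$ form a subgroup of index at most $6$. So, at the cost of a factor $12$, we may assume that $G$ is abelian, and that it consists of translations if $g(Z)=1$.

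Let $u=i_1\dots i_n$. Set $x_n=x$, $x_{j-1}=A_{i_j}(x_j)$, and $e_j=|Gx_j|$. Then $e_0=1$ and $e_{j-1}\leq e_j\leq de_{j-1}$. Put
\[
T=\lceil4\log_2(2d)\rceil,\qquad T'=T+L\cdot(d^T)!.
\]
It is enough to prove that
\begin{equation}\label{slow}
e_{s+T}\leq2d\,e_s\qquad\text{for }0\leq s\leq n-T'.
\end{equation}
Indeed, applying \eqref{slow} for $s=0,T,2T,\dots$, we get $e_n\leq(2d)^{n/T}d^{T'}\leq2^{n/4}d^{T'}$, and we can take $c=12d^{T'}$.

Suppose that \eqref{slow} fails for some $s$, and let $H$ be the stabilizer of $x_s$ in $G$. For $s+T\leq j\leq n$, let $k_j$ be the field generated over $\C$ by the orbit $Hx_j$. These fields increase with $j$. The group $H$ acts on $k_j$ through an abelian group $H_j$, and
\[
|H_j|\geq|Hx_j|=e_j/e_s>2d\geq4.
\]
We claim that for $s+T\leq j<j'\leq n$
\begin{equation}\label{claim}
k_{j+1}=k_j(x_{j+1}),\qquad\text{and }k_{j'}/k_j\text{ is a Galois extension}.
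\end{equation}
For the first statement, it suffices to show that $k_j(x_{j+1})$ is $H$-stable.

Assume that $g(k_j)=1$. Then $g(Z)=1$, and $Z/k_j$ is Galois with a group of translations. This group is abelian and commutes with $H$. Hence every intermediate field is $H$-stable and Galois over $k_j$, which proves \eqref{claim}.

Assume that $g(k_j)=0$. A finite abelian group of M\"obius transformations of order greater than four is cyclic. So $k_j=\C(t)$, where $H$ multiplies $t$ by roots of unity. Let $\pi$ be the map corresponding to $Z/k_j$. The extension $k_j(x_{j+1})/k_j$ has degree at most $d$. If it were branched over a point $b\neq0,\infty$, we would have $\beta_b(\pi)\geq1/d$. As $\pi$ is $H$-equivariant, the same would hold at all $|H_j|>2d$ points of the orbit of $b$, contrary to \eqref{rh}. Therefore $k_j(x_{j+1})=\C(t^{1/m})$ for some $m$. The group $H$ multiplies $t^{1/m}$ by roots of unity, so this field is $H$-stable and equals $k_{j+1}$. Repeating the argument with $t^{1/m}$ in place of $t$, we see that every $k_{j'}$ is generated by a root of $t$. This completes the proof of \eqref{claim}.

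By \eqref{claim}, the positive integers $\delta_j=[k_j:\C(x_j)]$ do not increase with $j$. Moreover, $\delta_{s+T}\leq(d^T)!$, because all elements of $Hx_{s+T}$ are roots of one equation of degree at most $d^T$ over $\C(x_s)$. By the choice of $T'$, there is $j$ with $s+T\leq j\leq n-L$ and $\delta_j=\delta_{j+L}$. Set $W=A_{i_{j+1}\dots i_{j+L}}$. Then
\[
[k_j(x_{j+L}):k_j]=[k_{j+L}:k_j]=\frac{\delta_{j+L}\deg W}{\delta_j}=\deg W.
\]
So the equation $W(X)=x_j$ is irreducible over $k_j$. It has a root in the Galois extension $k_{j+L}$, and hence all its roots lie there. Thus the Galois closure of $W$ embeds in $Z$, which contradicts Proposition \ref{long}.
\end{proof}

\begin{corollary}\label{small}
Let $x\in k$ be non-constant, $A_u(x')=x$, and $n=\deg A_u$. If $k(x')$ has genus at most one and $[k:\C(x)]>n\cdot n!$, then $[k(x'):k]\leq c\,2^{|u|/4}$.
\end{corollary}
\begin{proof}
The Galois group of the Galois closure of $k(x')/k$ acts on the field $Z$ of Lemma \ref{closure}. It fixes $x$, and the orbit of $x'$ has $[k(x'):k]$ elements. Now apply Proposition \ref{orbit}.
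\end{proof}

\section{Chains of curves}
Fix non-special systems $\A,\B$ of type $(r,d)$. For a curve $C$ with coordinate functions $x,y$, set
\[
p(C)=[\C(x,y):\C(x)],\qquad q(C)=[\C(x,y):\C(y)],
\]
and put $\Pi(C)=p(C)q(C)$ and $\tau(C)=p(C)/q(C)$. If $(A_u,B_v)$ maps a curve $C'$ onto $C$ with degree $\delta$, then $\delta\leq\deg A_u\deg B_v$. Also $p(C')\deg A_u=\delta p(C)$ and $q(C')\deg B_v=\delta q(C)$, whence
\begin{equation}\label{deg}
\tau(C')=\tau(C)\frac{\deg B_v}{\deg A_u},\qquad \Pi(C')=\Pi(C)\frac{\delta^2}{\deg A_u\deg B_v}.
\end{equation}

We say that there is a \emph{step} $C\to C'$
\begin{itemize}
\item with label $(i,\emptyset)$, if $\tau(C)\geq1$ and $(A_i,z)(C')=C$;
\item with label $(\emptyset,i)$, if $\tau(C)<1$ and $(z,B_i)(C')=C$.
\end{itemize}
Thus a step passes to a component of a preimage, always in the coordinate of larger degree. Only finitely many steps start at a given curve. A \emph{chain} of length $n$ is a sequence of steps $C_0\to\dots\to C_n$. If its label is $(u,v)$, then $(A_u,B_v)(C_n)=C_0$. We call the chain \emph{admissible} if $C_n$, and hence each $C_j$, has genus at most one.

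A curve is \emph{balanced} if $1/d\leq\tau(C)<d$. A step divides $\tau$ by a number in $[2,d]$ if $\tau\geq1$, and multiplies it by such a number otherwise. Hence a step from a balanced curve leads to a balanced curve, and any $d+1$ consecutive steps between balanced curves include steps of both kinds. Since $\max\{\tau,1/\tau\}\leq\Pi$, in any chain $C_j$ is balanced for $j\geq\log_2\Pi(C_0)$. Finally, by \eqref{deg}, a step multiplies $\Pi$ by at most $d$.

\begin{proposition}\label{contract}
There are computable $m=m(r,d)$ and $D=D(r,d)$ such that, in any admissible chain, $C_j$ is balanced and $\Pi(C_j)\leq D$ whenever $j\geq m\lceil\log_2\Pi(C_0)\rceil$.
\end{proposition}
\begin{proof}
Choose $m$ with $c^42^{-m/2}\leq1/2$. Set $n=d^m$ and $D_0=n(n\cdot n!)^2$. Consider an admissible chain of length $m$ with label $(u,v)$ and with $\Pi(C_0)>D_0$. Let $k=\C(x,y)$ and $\C(x',y')$ be the function fields of $C_0$ and $C_m$, so that $x=A_u(x')$ and $y=B_v(y')$.

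If $u\neq\emptyset$, then $\tau(C_j)\geq1$ for some $j<m$. Hence $\tau(C_0)\geq1/n$ and
\[
p(C_0)^2=\Pi(C_0)\tau(C_0)>(n\cdot n!)^2.
\]
By Corollary \ref{small}, $[k(x'):k]\leq c\,2^{|u|/4}$, and this is trivially true for $u=\emptyset$ as well. In the same way, $[k(y'):k]\leq c\,2^{|v|/4}$. Since $|u|+|v|=m$, the degree $\delta=[k(x',y'):k]$ is at most $c^22^{m/4}$. By \eqref{deg},
\[
\Pi(C_m)\leq\Pi(C_0)\,c^42^{m/2}2^{-m}\leq\Pi(C_0)/2.
\]
If instead $\Pi(C_0)\leq D_0$, then $\Pi(C_m)\leq nD_0$.

Thus $\Pi(C_{j+m})\leq\max\{\Pi(C_j)/2,\,nD_0\}$ in any admissible chain. It follows that $\Pi(C_{lm})\leq nD_0$ for $l\geq\log_2\Pi(C_0)$, and we can take $D=n^2D_0$.
\end{proof}

Curves of bounded degree still form continuous families. We now show that only boundedly many of them start a long admissible chain.

\begin{proposition}\label{rigid}
There is a computable $m'=m'(r,d)$ with the following property. Let $\N$ be the set of balanced curves $C$ with $\Pi(C)\leq D$ which start an admissible chain of length $m'$. Then $\N$ consists of rational curves, and $|\N|$ is bounded by a computable function of $r$ and $d$.
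\end{proposition}
\begin{proof}
Choose $l_2$ and then $l_1\geq l_2$ so that
\[
2^{3l_2/4}>cD,\qquad 2^{l_1}>2Dd^{l_2},
\]
and set $m'=(d+1)l_1$. Let $C\in\N$ have function field $k=\C(x,y)$. Take an admissible chain of length $m'$ starting at $C$, and let $k'\supset k$ be the function field of its last curve. Both words in the label of the chain have length at least $l_1$. Let $u$ and $v$ be their prefixes of lengths $l_1$ and $l_2$. Then $k'$ has genus at most one and contains elements $x',y'$ with $A_u(x')=x$ and $B_v(y')=y$.

Set $e_1=[k(x'):k]$ and $e_2=[k(y'):k]$. Since $e_1p(C)\geq\deg A_u$ and $e_2q(C)\geq\deg B_v$, we have
\begin{equation}\label{ee}
e_1\geq2^{l_1}/D>2d^{l_2}\geq2e_2,\qquad e_2\geq2^{l_2}/D>c\,2^{l_2/4}.
\end{equation}
By the last inequality and Proposition \ref{orbit}, applied to $\B$, the extension $k(y')/k$ is not Galois. Hence $k$ cannot have genus one, so $C$ is rational. Furthermore, $k(y')/k$ has at least three branch points, since a covering of the sphere with at most two is cyclic. Choose a coordinate on the normalization of $C$ in which three of these points are $0,1,\infty$. Then $x$ and $y$ become rational functions of degree at most $D$.

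Let $E_u$ and $E_v$ be the sets of critical values of $A_u$ and $B_v$. A branch point of $k(y')/k$ is mapped by $y$ into $E_v$, so $y\{0,1,\infty\}\subset E_v$. By \eqref{ee} and Lemma \ref{absorb}, applied to the extensions $k(x')$ and $k(y')$ of $k$ inside $k'$, the points $0,1,\infty$ are also branch points of $k(x')/k$. Hence $x\{0,1,\infty\}\subset E_u$.

Next, apply Lemma \ref{absorb} to the extensions $\C(x')$ and $k$ of $\C(x)$ inside $k'$. Since $\deg A_u>2D$, all critical values of $x$ lie in $E_u$. Since $\deg B_v>cD\geq2D$, all critical values of $y$ lie in $E_v$ for the same reason.

There are $r^{l_1+l_2}$ possible pairs $(u,v)$, and $|E_u|,|E_v|\leq2d^{l_1}$. For each pair, Lemma \ref{count} gives a computable bound for the number of possible functions $x$ and $y$, and these functions determine $C$.
\end{proof}

Propositions \ref{contract} and \ref{rigid} together give the main result of this section.

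\begin{theorem}\label{nucleus}
There is a computable integer $N_0=N_0(r,d)$ such that $|\N|\leq N_0$ and, in every admissible chain $C_0\to\dots\to C_n$,
\[
C_j\in\N\qquad\text{for}\quad N_0\lceil\log_2\Pi(C_0)\rceil\leq j\leq n-N_0.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t5}]
Set $n=N_0\lceil\log_2\Pi(C)\rceil+N_0$. Take $u,v$ of length at least $n$ such that $(A_u,B_v)^{-1}(C)$ has a component $C'$ of genus at most one. Consider the curves $(A_s,B_t)(C')$, where $s$ and $t$ are suffixes of $u$ and $v$. Start with $(s,t)=(u,v)$, and repeatedly delete the first letter of $s$ if the current curve has $\tau\geq1$, and the first letter of $t$ otherwise. This gives an admissible chain of length $n$ starting at $C$. By Theorem \ref{nucleus}, it contains a curve from $\N$.
\end{proof}

\begin{remark}
For $r=1$, Theorem \ref{t5} recovers the bound of \cite{fin} for the number of solutions of \eqref{semi} with given non-special $A$ and $B$. Indeed, the graph $x=X(y)$ of a solution is invariant under $(A,B)$, so it is the image of some $C\in\N$ under a map $(A^{\circ i},B^{\circ j})$. If $X'$ arises from the same $C$ with exponents $i',j'$, then $X\circ B^{\circ(i'+j)}=X'\circ B^{\circ(i+j')}$. Hence one of $X,X'$ is the composition of the other with an iterate of $B$.
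\end{remark}

\section{Relations in non-special semigroups}
Let $\Delta$ be the diagonal of $\P^1\times\P^1$. Note that $\Pi(\Delta)=\tau(\Delta)=1$.

\begin{proof}[Proof of Theorem \ref{t1}]
For words $s,t$, set $C(s,t)=(A_s,B_t)(\Delta)$. By \eqref{deg}, $\tau(C(s,t))=\deg A_s/\deg B_t$. Consider the automaton whose vertices are the curves of $\N$ and the curves $C(s,t)$ with $|s|+|t|<N_0$. Its edges are all steps between these curves, and its marked vertex is $\Delta$. It has at most $N=N_0+(2r)^{N_0}$ vertices.

If it accepts $(u,v)$, then $(A_u,B_v)(\Delta)=\Delta$, that is, $A_u=B_v$.

Conversely, let $A_u=B_v$, so that $C(u,v)=\Delta$. Start with $(s,t)=(u,v)$. As long as $s$ and $t$ are not both empty, delete the first letter of $s$ if $\deg A_s\geq\deg B_t$, and the first letter of $t$ otherwise. The word to be shortened is never empty. The curves $C(s,t)$ so obtained form an admissible chain from $\Delta$ to $\Delta$ with label $(u,v)$. By Theorem \ref{nucleus}, those with $|s|+|t|\geq N_0$ belong to $\N$. Hence the chain is a path in the automaton.
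\end{proof}

Now take $\B=\A$. Write $i$ for the label $(i,\emptyset)$ and $\bar i$ for the label $(\emptyset,i)$. The sequences of labels along paths from $\Delta$ to $\Delta$ form a regular language $\mathcal R(\A)$ in the alphabet $\Sigma\sqcup\bar\Sigma$, recognized by a non-deterministic automaton with at most $N$ states. By \eqref{deg}, a path from $\Delta$ with label $(u',v')$ ends at a curve with $\tau=\deg A_{v'}/\deg A_{u'}$, and this number determines the kind of the next step. Therefore each relation $(u,v)$ corresponds to exactly one word of $\mathcal R(\A)$. This word has length $|u|+|v|$ and depends only on $u$, $v$, and the degrees $\deg A_i$. The trivial relations correspond to the language
\[
\mathcal R_0=\{i_1\bar i_1i_2\bar i_2\dots i_n\bar i_n:\ n\geq0\},
\]
which is recognized with $r+1\leq N$ states. For the elementary facts about regular languages used below, see \cite{HU}.

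\begin{proof}[Proof of Theorem \ref{t2}]
Suppose that two languages are recognized by non-deterministic automata with at most $N$ states. Then their symmetric difference is recognized by a deterministic automaton with at most $M=4^N$ states, so it is either empty or contains a word of length at most $M$. Applying this to $\mathcal R(\A)$ and $\mathcal R(\A')$ gives the first statement. Applying it to $\mathcal R(\A)$ and $\mathcal R_0$ gives the second.
\end{proof}

The automaton also provides normal forms. Let $n_\A(t)$ be the number of elements of $S(\A)$ of degree at most $t$.

\begin{proposition}\label{growth}
For a non-special system $\A$, there is a regular language $\mathcal L$ such that $u\mapsto A_u$ is a bijection from $\mathcal L$ to $S(\A)$. Furthermore, $n_\A(t)\asymp t^\rho(\log t)^k$ for some real $\rho\geq0$ and integer $k\geq0$.
\end{proposition}
\begin{proof}
Comparing degrees, we see that an element of $S(\A)$ is represented by finitely many words, none of which is a proper prefix of another. Let $\mathcal L$ consist of the lexicographically smallest representatives. Then $u\notin\mathcal L$ if and only if $u$ is obtained by erasing the barred letters from a word of $\mathcal R(\A)$ which has a prefix $w\,i\,\bar j$ with $w\in\mathcal R_0$ and $j<i$. Regular languages are closed under intersections, homomorphic images, and complements. Hence $\mathcal L$ is regular.

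The estimate is now a standard count of paths. Take a deterministic automaton for $\mathcal L$, and give an edge labelled $i$ the length $\log\deg A_i$. Let $\Gamma$ be a strongly connected component containing a cycle. Choose $\rho_\Gamma\geq0$ so that the adjacency matrix of $\Gamma$, in which an edge of length $\lambda$ has weight $e^{-\rho_\Gamma\lambda}$, has spectral radius one. Normalizing the weights by a positive eigenvector gives a random walk on $\Gamma$ in which each path of length $\lambda$ has probability $\asymp e^{-\rho_\Gamma\lambda}$.

An infinite path has at least one, and boundedly many, initial segments with length in $[\lambda,\lambda+\log d]$. So the number of paths in $\Gamma$ from a given vertex with length in this interval is $\asymp e^{\rho_\Gamma\lambda}$. Each of them can be continued to any given vertex of $\Gamma$ by boundedly many edges. Hence, for a large fixed $\kappa$, the number of paths between two given vertices of $\Gamma$ with length in $[n\kappa,(n+1)\kappa)$ is $\asymp e^{\rho_\Gamma\kappa n}$ for all $n\geq0$.

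Divide the accepted paths into finitely many classes according to their last vertex and the edges they use between components. Suppose that a non-empty class passes through $l$ components containing cycles, with exponents $\rho_1,\dots,\rho_l$. Then the number of its paths of length at most $\log t$ has the order of
\[
\sum_{n_1+\dots+n_l\leq(\log t)/\kappa}e^{\kappa(\rho_1n_1+\dots+\rho_ln_l)}.
\]
If all $\rho_i$ vanish, this is $\asymp(\log t)^l$. Otherwise it is $\asymp t^{\rho}(\log t)^{\mu-1}$, where $\rho=\max\rho_i$ is attained $\mu$ times. Summing over the classes completes the proof.
\end{proof}

\section{Orbits over number fields}
Let $\A=\B$ be a non-special system defined over a number field $K$. Since $h(A_i(a))=\deg A_i\cdot h(a)+O(1)$, summing a geometric series gives a constant $c_0$ such that
\begin{equation}\label{tate}
\left|\frac{h(A_u(a))}{\deg A_u}-h(a)\right|\leq c_0
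\end{equation}
for all words $u$ and all $a\in\P^1(\Qb)$.

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\mathcal V$ be the set of curves which occur in admissible chains starting at $\Delta$. By Theorem \ref{nucleus}, each of them is reached in at most $N_0$ steps from $\Delta$ or from a curve of $\N$. So $\mathcal V$ is finite. Hence the set $\mathcal W$ of curves of genus at least two reached in one step from $\mathcal V$ is finite as well. All these curves are defined over $\Qb$. By Faltings' theorem \cite{Fal}, the set $E$ of $K$-points lying on curves of $\mathcal W$ is finite. Also, there is $c_1$ such that all algebraic points $(x,y)$ on curves of $\mathcal V$ satisfy
\begin{equation}\label{comp}
h(x)\leq c_1(h(y)+1),\qquad h(y)\leq c_1(h(x)+1).
\end{equation}

By Northcott's theorem, we may restrict attention to points $a\in\P^1(K)$ such that $h(a)\geq2c_0+1$ and $h(a)-c_0$ exceeds the heights of the coordinates of all points of $E$. By \eqref{tate}, no point $(A_s(a),A_t(a))$ then belongs to $E$.

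Suppose that $A_u(a)=A_v(a)$. We construct a chain starting at $\Delta$, keeping track of suffixes $s,t$ of $u,v$ such that the current curve $C\in\mathcal V$ contains $(A_s(a),A_t(a))$. Initially $(s,t)=(u,v)$. If $\tau(C)\geq1$ and $s=is'$, we replace $s$ by $s'$ and pass to a component of $(A_i,z)^{-1}(C)$ containing $(A_{s'}(a),A_t(a))$. If $\tau(C)<1$ and $t\neq\emptyset$, we do the same in the second coordinate. The new curve contains a $K$-point outside $E$, so it is not in $\mathcal W$. Therefore it belongs to $\mathcal V$.

When the process stops, one of $s,t$ is empty. By \eqref{tate} and \eqref{comp}, the other represents a function of degree at most
\[
c_1\frac{h(a)+1}{h(a)-c_0}\leq2c_1.
\]
Thus the final triple $(C,s,t)$ belongs to a finite set independent of $a$, $u$, and $v$. For each such triple with $(A_s,A_t)(\Delta)\neq C$, only finitely many $a$ satisfy $(A_s(a),A_t(a))\in C$, and we exclude them. For the remaining $a$ we have $(A_s,A_t)(\Delta)=C$. Writing $u=u's$ and $v=v't$, we obtain
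\[
(A_u,A_v)(\Delta)=(A_{u'},A_{v'})(C)=\Delta,
\]
that is, $A_u=A_v$.
\end{proof}

Because of the use of Faltings' theorem, the exceptional set in Theorem \ref{t3} is not effectively determined.

\begin{proof}[Proof of Theorem \ref{t4}]
Enlarge $K$ so that $a\in\P^1(K)$. Choose $h_0>2c_0$ larger than the heights of all exceptional points of Theorem \ref{t3}. The orbit of $a$ has finitely many points of height less than $h_0$. Among the images of these points under the $A_i$, together with $a$ itself, let $a_1,\dots,a_m$ be those of height at least $h_0$. Every point of the orbit of height at least $h_0$ has the form $A_u(a_j)$, and in particular $m\geq1$.

By \eqref{tate}, $h(A_u(a_j))\asymp\deg A_u$, and the map $F\mapsto F(a_1)$ is injective. Hence, for some constant $c_2$,
\[
n_\A(t/c_2)\leq n_a(t)\leq m\,n_\A(c_2t)+O(1).
\]
The first assertion now follows from Proposition \ref{growth}. The pair $(\rho,k)$ depends only on the degrees and the relations of $\A$, so the second follows from Theorem \ref{t2}.

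Assume now that $\A$ is free and that the degrees are not all powers of one integer. The numbers $\log\deg A_i$ then generate a dense subgroup of $\mathbb R$. By the renewal theorem (\cite{Fe}, Chapter XI), $n_\A(t)\sim\gamma t^\rho$, where $\gamma>0$ and $\sum_i(\deg A_i)^{-\rho}=1$.

For a point $b$ with $h(b)>c_0$, let $w_b(t)$ be the number of words $u$ with $h(A_u(b))\leq t$. We first check that $w_b(t)/t^\rho$ has a finite limit (compare \cite{BHZ}). Sort the words by their suffixes $s$ of a large length $l$. By \eqref{tate}, all limit points of $w_b(t)/t^\rho$ lie between the two numbers
\[
\gamma\sum_{|s|=l}\bigl(h(A_s(b))\pm c_0\bigr)^{-\rho}.
\]
Their ratio tends to one as $l\to\infty$, since $h(A_s(b))\geq2^l(h(b)-c_0)$. So the limit exists.

Order the pairs $(u,j)$, $1\leq j\leq m$, first by $|u|$ and then lexicographically. Call $(u,j)$ redundant if $A_u(a_j)=A_v(a_{j'})$ for a smaller pair $(v,j')$. If $(s,j)$ is redundant, then so is $(us,j)$ for every $u$. Let $I_j$ be the set of words $s$ such that $(s,j)$ is redundant, but $(s',j)$ is not redundant for any proper suffix $s'$ of $s$. Then
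\begin{equation}\label{sum}
n_a(t)=\sum_{j=1}^m\Bigl(w_{a_j}(t)-\sum_{s\in I_j}w_{A_s(a_j)}(t)\Bigr)+O(1).
\end{equation}
No word of $I_j$ is a suffix of another, and the numbers $(\deg A_i)^{-\rho}$ form a probability distribution on $\Sigma$. Hence $\sum_{s\in I_j}(\deg A_s)^{-\rho}\leq1$. By \eqref{tate},
\[
w_{A_s(a_j)}(t)\leq n_\A\Bigl(\frac{t}{(h(a_j)-c_0)\deg A_s}\Bigr)\leq c_3\,t^\rho(\deg A_s)^{-\rho},
\]
where $c_3$ does not depend on $s$ or $t$. Dividing \eqref{sum} by $t^\rho$ and using dominated convergence, we conclude that $n_a(t)/t^\rho$ has a finite limit. The limit is positive because $n_a(t)\geq n_\A(t/c_2)$.
\end{proof}

\begin{remark}\label{sharp}
We finish with examples showing that special functions must be excluded.

Theorem \ref{t1} fails for $\A=\B=(z^2,z^3)$. Suppose that an automaton with fewer than $n$ vertices accepts the relation $(1^n2^n,2^n1^n)$, where exponents denote repeated letters. The first $n$ edges of the accepting path contain a cycle, with label $(1^i,2^j)$ and $i+j>0$. Removing this cycle gives an accepted pair of words which represent functions of different degrees.

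Theorem \ref{t2} fails for the systems $(z^2,\zeta z^2)$, where $\zeta$ is a primitive $n$th root of unity. The words of length $l$ represent the functions $\zeta^jz^{2^l}$, $0\leq j<2^l$. So non-trivial relations exist, but only between words of length greater than $\log_2n$.

Theorem \ref{t3} fails for $(z^2,2z^2,z^3)$. Given $m\geq1$, choose $k,l$ with $1<3^k/2^l<1+1/m$, and set $j=m(3^k-2^l)$. Then $0<j<2^l$, so $2^jz^{2^l}$ and $z^{3^k}$ are distinct elements of the semigroup. They take the same value at $a=2^m$.
\end{remark}

\end{document}
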